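# Speed and Lévy fluctuations of semi-pushed fronts

Claude

*Autonomous unpublished manuscript*

**Abstract.** Birzu, Hallatschek and Korolev predicted a class of noisy fronts, called semi-pushed, whose speed correction and diffusivity are of order $N^{1-\alpha}$ with $1<\alpha<2$. We prove that the speed is $c-(C+o(1))N^{1-\alpha}$, with an explicit $C>0$, and that on the time scale $N^{\alpha-1}$ the front position converges to an explicit pure-jump Lévy process. The results cover the whole semi-pushed range. They hold for the reaction–diffusion equation with Wright–Fisher noise and for rank-dependent branching–selection particle systems.

## 1. The problem and the results

Let $f\in C^2[0,1]$ satisfy $f(0)=f(1)=0$, $f>0$ on $(0,1)$, $f'(0)=1$ and $f'(1)<0$. Let $c$ be the minimal wave speed of $\partial_tu=\frac12\partial_x^2u+f(u)$, and let $W$ be the corresponding decreasing wave:
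$$\tfrac12W''+cW'+f(W)=0,\qquad W(-\infty)=1,\quad W(0)=\tfrac12,\quad W(\infty)=0 .$$
The front is *pulled* if $c=\sqrt2$ and *fully pushed* if $c>3/2$. We assume throughout that it is *semi-pushed*, meaning $\sqrt2<c<3/2$. Put
$$\beta=\sqrt{c^2-2},\quad q=c-\beta,\quad k=c+\beta,\quad \alpha=k/q\in(1,2),\quad T_N=N^{\alpha-1}.$$
The standard example is $f(u)=u(1-u)(1+Bu)$ with $2<B<4$, for which $\alpha=B/2$.

We study two random perturbations.

**Model I.** The stochastic equation, driven by space-time white noise,
$$\partial_tu=\tfrac12\partial_x^2u+f(u)+\sqrt{u(1-u)/N}\;\dot{\mathcal W}.$$

**Model II.** $N$ particles perform independent Brownian motions and are ranked from the right. For $j<i$, the particle of rank $i$ jumps onto the particle of rank $j$ at rate $\pi_{ij}$, where
$$0\le\pi_{ij}\le C/N,\qquad \sum_{j\le n<i}\pi_{ij}=Nf(n/N)\quad(0<n<N).\tag{1}$$
Here $u_t(x)$ is the fraction of particles to the right of $x$.

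The sampling dynamics of Groisman and Soprano-Loto [GS], run with replacement, satisfy (1). For the standard example, draw three particles. At rate $N/3$ the middle one jumps onto the rightmost, and at rate $N(1+B)/3$ the leftmost jumps onto the middle one.

In both models $u_0=\mathbf 1_{x<0}$. As in [BHK], the front position is measured by mass:
$$X_t=X(u_t),\qquad X(u)=\int(u(x)-\mathbf 1_{x<0})\,dx .$$

### Previous results

- Birzu, Hallatschek and Korolev [BHK] predicted the order $N^{1-\alpha}$ from a cutoff argument and simulations. The earlier cutoff theory [KNS] gives a different exponent.
- For pulled fronts, the Brunet–Derrida speed correction of order $(\log N)^{-2}$ was proved for Model I by Mueller, Mytnik and Quastel [MMQ]. Maillard [Ma] proved the Lévy fluctuations predicted in [BDMM] for $N$-particle branching Brownian motion.
- For fully pushed fronts in Model I, Etheridge, Forien, Hughes and Penington [EFHP] proved convergence to Brownian motion with drift on the time scale $N$. They state that the behaviour of the front position in the remaining pushed range is fully open.
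- In the semi-pushed range, Tourniaire [T] and Foutel-Rodier, Schertzer and Tourniaire [FST] obtained the time scale $N^{\alpha-1}$ and an $\alpha$-stable limit for a linear model. It is a branching Brownian motion without interaction, in which the speed is an input parameter.
- For the sampling dynamics, [GS] prove that the speeds satisfy $\liminf v_N\ge c$, without a rate. Mercer [Me] obtains the correction for a class of pulled rank-dependent systems.

### New results

It is classical that $W(x)\sim ae^{-kx}$ as $x\to\infty$, for some $a>0$ [AW]. Put $J=\int W'^2e^{2cx}dx$ and $b=ka/J$.

Let $\mathsf W$ be the mean-one limit of the additive martingale with parameter $q<\sqrt2$ of standard binary branching Brownian motion. Put $G(z)=1-\mathbb Ee^{-z\mathsf W}$. Then $\hat G(y)=G(e^{qy})$ is the Fisher–KPP wave [Ky]:
$$\tfrac12\hat G''-c\hat G'+\hat G=\hat G^2.\tag{2}$$
Define
$$K=\frac1\beta\int\hat G(y)^2e^{-ky}dy,\qquad \kappa=\omega K\beta ab^\alpha,\qquad \omega=\begin{cases}2(q/2)^\alpha&\text{in Model I},\\ k&\text{in Model II}.\end{cases}$$
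The integral converges because $2q>k$. Let $\mathcal Y$ be the Lévy process with
$$\mathbb Ee^{\gamma\mathcal Y_t}=e^{t\Lambda(\gamma)},\qquad \Lambda(pq)=-\kappa\,\frac{p\,\Gamma(\alpha-p)}{\Gamma(1-p)}\quad(p<1).$$
Equivalently, $e^{q\mathcal Y}$ is the stochastic exponential of the centred stable process with Lévy measure $\kappa z^{-1-\alpha}dz/\Gamma(-\alpha)$ on $(0,\infty)$.

The following statements hold in both models.

**Theorem A.** There is $x_0\in\mathbb R$ such that, as $N\to\infty$, the $L^1(\mathbb R)$-valued process
$$\big(u_{tT_N}(\cdot+ctT_N)-\mathbf 1_{x<0}\big)_{t>0}$$
converges in finite-dimensional distributions to $\big(W(\cdot-x_0-\mathcal Y_t)-\mathbf 1_{x<0}\big)_{t>0}$.

**Theorem B.** There is $\gamma_0>0$ with the following property. For $|\gamma|\le\gamma_0$ and $\epsilon>0$ there are $C,N_0$ such that, for all $N\ge N_0$ and all $t\ge0$,
$$\big|\log\mathbb Ee^{\gamma(X_t-ct)}-\Lambda(\gamma)\,t/T_N\big|\le C+\epsilon\,t/T_N .$$

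**Corollary C.** Every limit point $v_N$ of $\mathbb EX_t/t$ as $t\to\infty$, and almost surely every limit point of $(X_n/n)_{n\in\mathbb N}$, satisfies
$$v_N=c-\Big(\frac{\kappa\,\Gamma(\alpha)}q+o(1)\Big)N^{1-\alpha}.$$
Also, $\operatorname{Var}X_{tT_N}\to t\operatorname{Var}\mathcal Y_1\in(0,\infty)$ for each $t>0$.

For example, let $f(u)=u(1-u)(1+3u)$. Then $W=(1+e^{\sqrt3x})^{-1}$ and $b=81\sqrt3/(80\pi)$. The Ablowitz–Zeppetella solution of (2) gives $G(z)=z/(1+\sqrt z)^2$ and $K=2$. So in Model I,
$$v_N=\frac5{2\sqrt3}-\frac{729+o(1)}{640\sqrt5\,\pi\,\sqrt N}.$$

We do not treat the endpoint $c=3/2$, or the predictions of [BHK] on genetic diversity.

### Method

We follow the strategy of [GS]. The distribution function solves a reaction–diffusion equation up to an error of variance $O(1/N)$, and monotone comparison turns finite-time information into bounds on the speed.

To reach precision $N^{1-\alpha}$, we must follow the front for a time of order $T_N$. During that time, rare excursions far ahead of the front displace it by amounts of order one. The new point is that their mass reaches the front so gradually that the profile stays close to a translate of $W$. If $s$ denotes that translation, then $e^{qs}$ follows a martingale, whose law we identify using (2).

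We borrow the subtraction of the stochastic convolution from [DD], and the use of an ODE to track the phase from [KS]. The logarithmic response to an excursion is the mechanism of [BDMM]. The role of $\mathsf W$ in the semi-pushed range appears in [T].

## 2. Preliminaries

We work with $V_t(x)=u_t(x+ct)$. Write
$$\langle\varphi,\phi\rangle=\int\varphi\phi\,dx,\qquad g(v)=f(v)-v,\qquad \mathcal A^*=\tfrac12\partial^2-c\partial+1 .$$
Thus $|g(v)|\le Cv^2$ and $\mathcal A^*e^{qx}=\mathcal A^*e^{kx}=0$. Let $\mathsf p_t$ be the heat kernel, $P_t$ the semigroup of $\frac12\partial^2+c\partial$, and $S_t=e^tP_t$. Completing the square gives
$$e^{qx}S_t\phi(x)=\int \mathsf p_t(y-x-\beta t)\,e^{qy}\phi(y)\,dy.\tag{3}$$

**The wave.** At $+\infty$, $W$ and $-W'/k$ both equal $ae^{-kx}(1+O(e^{-kx}))$. The positive function $\psi=-W'e^{2cx}/J$ satisfies
$$\tfrac12\psi''-c\psi'+f'(W)\psi=0,\qquad\langle W,\psi'\rangle=1.\tag{4}$$
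On $x\ge0$ we have $\psi=be^{qx}(1+O(e^{-kx}))$, and $q\psi-\psi'$ is bounded. On $x\le0$ we have $\psi+|\psi'|\le Ce^{2cx}$. Integrating the wave equation against $e^{kx}$ gives
$$\langle g(W),e^{kx}\rangle=\beta a.\tag{5}$$

**States and monotonicity.** A *state* of Model I is a measurable function $\mathbb R\to[0,1]$ equal to $1$ near $-\infty$ and to $0$ near $+\infty$. From every state a solution exists, is unique in law, and remains a state [MMR, Theorem 1.1]. A state of Model II is the tail function of $N$ points.

Both processes are strong Markov and translation invariant. They are also *monotone*: if $V_0\le V_0'$, then $V_t$ is stochastically dominated by $V_t'$. For Model I this is the standard comparison principle combined with uniqueness in law; see [MMQ] and [BMS, Lemma 2.3]. For Model II, couple jumps and Brownian increments by rank, as in [GS]. A jump acts on $NV(x)$ by the nondecreasing map $n\mapsto n+\mathbf 1_{j\le n<i}$, so it preserves order.

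**Martingales.** In both models, using (1) in the second,
$$d\langle V_t,\varphi\rangle=\big(\langle V_t,\mathcal A^*\varphi\rangle+\langle g(V_t),\varphi\rangle\big)dt+dM_t(\varphi).\tag{6}$$
The predictable bracket of $M(\varphi)$ grows at rate
$$\text{I: }\ \frac1N\langle V(1-V),\varphi^2\rangle,\qquad \text{II: }\ \frac1{N^2}\sum_i\varphi(x_i)^2+\frac1{N^2}\sum_{j<i}\pi_{ij}\Big(\int_{x_i}^{x_j}\varphi\Big)^2,\tag{7}$$
where $x_1\ge\dots\ge x_N$ are the positions in the moving frame. We also use (6) for time-dependent test functions and in mild form. The *drift* of a process means its $dt$-coefficient.

**Lemma 1.** Write $V_t=P_tV_0+\int_0^tP_{t-\tau}f(V_\tau)d\tau+\mathsf n_t$. Then
$$\mathbb E\,\mathsf n_t(x)^2\le(3+\sqrt t)\,N^{-1}P_t(1-V_0)(x).$$

*Proof.* In Model I, use (7), $\mathsf p_v^2\le(2\pi v)^{-1/2}\mathsf p_v$, and $\mathbb E(1-V_\tau)\le P_\tau(1-V_0)$.

In Model II, let $\chi_\tau(y)$ be the probability that a Brownian motion with drift $-c$, started at $y$ at time $\tau$, exceeds $x$ at time $t$. Then
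$$\Sigma:=\mathbb E\int_0^t\sum\pi_{ij}\big(\chi_\tau(x_j)-\chi_\tau(x_i)\big)d\tau=N\big(\mathbb EV_t-P_tV_0\big)(x)\le NP_t(1-V_0)(x).$$
The jumps contribute at most $\Sigma/N^2$ to the variance. Itô's formula for the nonnegative process $\sum_i\chi_\tau(1-\chi_\tau)(x_i)$ gives
$$\mathbb E\int_0^t\sum_i\chi_\tau'(x_i)^2d\tau\le NP_t(1-V_0)(x)+\Sigma,$$
which bounds the Brownian contribution. ∎

**Tail functionals.** Fix $\mu_0>0$ with $f(v)\ge2\mu_0(1-v)$ on $[\frac12,1]$. Fix $\lambda\in(0,q]$ with $2\lambda^2+2c\lambda\le\mu_0$. Put
$$Z_\nu=\langle V,e^{\nu x}\rangle,\qquad \bar Z_\nu=\langle1-V,e^{-\nu x}\rangle,\qquad F_1=Z_q+\bar Z_\lambda,\qquad F_2=Z_c+\bar Z_{2\lambda},$$
$$d(V)=\langle|V-W|,\,e^{qx}+e^{-\lambda x}\rangle .$$
We have $F_2(W)<\infty$. By (6), the drift of $F_i$ is at most $CF_i$. With $\lambda_1=\min(\beta,\lambda)$,
$$\int_{|x|>R}|V-W|(e^{qx}+e^{-\lambda x})\,dx\le Ce^{-\lambda_1R}\,(1+F_2(V)).\tag{8}$$

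## 3. The front over a time of order $T_N$

### 3.1 Set-up

Let $A$ be large and put $\delta=A^{-m}$. The exponent $m$ is a large constant depending only on $f$; we impose finitely many lower bounds on it below. Let
$$\mathcal N=\{\text{states }V:\ d(V)\le\delta,\ F_2(V)\le N^{\alpha/2}\}.$$
In this section $V_0\in\mathcal N$, and $t_N$ is a sequence with $t_N/T_N\to T\in(0,\infty)$. We write $L=\log N$.

Constants $C$ and $\mu>0$ may depend on $T$, but not on $A$, $m$ or $N$. Constants $C_A$ may also depend on $A$. The symbols $o(1)$, $o_P(1)$ and "with high probability" refer to $N\to\infty$ with $A$ fixed, uniformly in $V_0\in\mathcal N$.

Decompose $V=U+\eta$ and $\eta=\eta^0+\eta^1$, where
$$U_t=S_tW+\int_0^tS_{t-\tau}g(V_\tau)d\tau,\qquad\eta^0_t=S_t(V_0-W),\qquad\eta^1_t=\int_0^tS_{t-\tau}\,dM_\tau .$$
Define the phase $s$ and the remainders $r,w$ by
$$r_t=U_t(\cdot+s_t)-W,\qquad w_t=V_t(\cdot+s_t)-W,\qquad \dot s_t=\langle r_t,\psi\rangle,\quad s_0=0 .$$
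This is a locally Lipschitz ODE for $s$. Define the martingale
$$H_t=1+M_t(bqe^{qx}).$$

Since $\alpha<2$, we can fix $\theta$ with $2c/3<\theta<q$. Then also $2\theta>k$. We use the norms
$$\|r\|=\|re^{cx}\|_{L^2},\qquad\|r\|_1=\|re^{cx}\|_{H^1},\qquad|w|_*=\|w\min(e^{cx},e^{\theta x})\|_{L^2}.$$

Let $\sigma$ be the minimum of $t_N$ and the first time at which one of the following holds:
$$H\notin(A^{-1},A),\quad e^{qs}\notin(A^{-2},A^2),\quad F_1\ge A^3,\quad F_2\ge AN^{\alpha/2},\quad\int_0^t|\eta_\tau|_*^2d\tau\ge\delta.\tag{9}$$
A particle jump at most doubles $Z_\nu$, does not increase $\bar Z_\nu$, and increases $H$ by at most $CZ_q$. Hence, up to and including time $\sigma$,
$$A^{-1}\le H\le C_A,\qquad F_1\le2A^3,\qquad F_2\le2AN^{\alpha/2}.\tag{10}$$

### 3.2 Noise near the front is small

Put $e_n(t)=\int_n^{n+1}e^{2qx}\eta^1_t(x)^2dx$ for $n\in\mathbb Z$.

**Lemma 2.**

(i) If $\varphi_t$ is predictable and $|\varphi_t(y)|\le C_Ae^{qy}\min(1,e^{-2\beta(y-\sqrt L)})$, then
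$$\sup_{t\le\sigma}\Big|\int_0^tdM_\tau(\varphi_\tau)\Big|=o_P(1).$$

(ii) $\mathbb E\int_0^\sigma e_n\,dt\le C_A$ for all $n$. For $n\le\sqrt L$ the bound improves to $C_AL^{-1/2}$.

(iii) $\int_0^\sigma|\eta^1|_*^2dt=o_P(1)$. Moreover,
$$\int_0^\infty|\eta^0_t|_*^2dt\le C\delta^2,\qquad \langle|\eta^0_t|,e^{qx}\rangle\le\delta,\qquad |\eta^0_t|_*\le Ct^{-1/2}.$$

*Proof.* Define a measure $\Theta_t$ by
$$\text{I: }\ N^{-1}V(1-V)e^{2qy}dy,\qquad\text{II: }\ N^{-2}\sum_j\big(e^{2qx_j}\delta_{x_j}(dy)+e^{qx_j+qy}\mathbf 1_{y<x_j}dy\big).$$
By (7) and Cauchy–Schwarz, the bracket of $M(\varphi)$ grows at rate at most $C\int\varphi^2e^{-2qy}\Theta_t(dy)$.

Conversely, $\Theta_t(\mathbb R)$ is at most $C$ times the bracket rate of $H$, and $H$ is bounded up to $\sigma$. Also, $\Theta_t((-\infty,R])\le C_Ae^{2qR}/N$ for $R\ge0$ and $t<\sigma$. With $\epsilon_0=(2-\alpha)/(4q)$, this gives
$$\mathbb E\int_0^\sigma\Theta_t(\mathbb R)\,dt\le C_A,\qquad\int_0^\sigma\Theta_t((-\infty,\epsilon_0L])\,dt\le C_AN^{(\alpha-2)/2}.\tag{11}$$
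Doob's inequality now gives (i).

In terms of the Bessel function $K_0(x)\le\sqrt{\pi/(2x)}\,e^{-x}$,
$$\int_0^\infty\mathsf p_v(y-\beta v)^2dv=\pi^{-1}e^{2\beta y}K_0(2\beta|y|)\le C|y|^{-1/2}.\tag{12}$$
Apply (3) and the Itô isometry to the noise stopped at $\sigma$. Together with (12), this yields
$$\mathbb E\int_0^\sigma e_n\,dt\le C\,\mathbb E\int_0^\sigma\!\!\int(1+|y-n|)^{-1/2}\,\Theta_t(dy)\,dt .$$
So (11) gives (ii).

The first claim of (iii) follows because $|\eta^1|_*^2\le C\sum_ne^{-\mu|n|}e_n$. The other claims follow from (3), (12) and Minkowski's inequality, since $\langle|V_0-W|,e^{qx}\rangle\le\delta$. ∎

### 3.3 Stability of the shape

**Lemma 3.** For $t\le\sigma$,
$$\|r_t\|^2\le CA^6\int_0^te^{-\mu(t-\tau)}|\eta_\tau|_*^2\,d\tau .$$
Consequently,
$$\sup_{t\le\sigma}\|r_t\|^2+\int_0^\sigma\big(|w_t|_*^2+\dot s_t^2\big)dt\le CA^6\delta.\tag{13}$$

*Proof.* Let $\rho=re^{cx}$ and $\rho_0=-W'e^{cx}/\sqrt J$. Let $Q_R=f'(W)$ on $x>-R$ and $Q_R=\frac12$ on $x\le-R$. We first show that, for large $R$,
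$$\int\Big(-\tfrac12\rho'^2+\big(Q_R-\tfrac{c^2}2\big)\rho^2\Big)dx-\langle\rho,\rho_0\rangle^2\le-\mu\|\rho\|_{H^1}^2.\tag{14}$$

The operator $\frac12\partial^2+f'(W)-c^2/2$ has essential spectrum in $(-\infty,-\beta^2/2]$. It has the positive unit eigenfunction $\rho_0$, with eigenvalue $0$. So $0$ is its top eigenvalue, and is simple and isolated. This proves (14) for $R=\infty$, with the $L^2$ norm on the right.

For finite $R$, take $\chi_1^2+\chi_2^2=1$ with $\chi_1$ supported in $(-\infty,-R/2]$, $\chi_2$ supported in $[-R,\infty)$, and $|\chi_i'|\le C/R$. The integral in (14) is the sum of the integrals for $\chi_1\rho$ and $\chi_2\rho$, up to $O(R^{-2})\|\rho\|_2^2$. On the support of $\chi_1$, the potential $Q_R-c^2/2$ is at most $-\frac12$. To $\chi_2\rho$ we apply the case $R=\infty$, noting that $\|(1-\chi_2)\rho_0\|_2\to0$. This gives the $L^2$ bound. The $H^1$ bound follows because $Q_R$ is bounded.

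Put $\tilde\eta=\eta(\cdot+s)$, so that $w=r+\tilde\eta$. Then $r_0=0$ and
$$\partial_tr=\tfrac12r''+cr'+\dot s\,(W'+r')+\mathcal R,\qquad\mathcal R=r+g(W+w)-g(W).$$
Since $g(V)e^{cx}\in L^2_{\rm loc}(dt;L^2)$, parabolic regularity justifies the energy identity for $\|r\|^2$. We bound $r\mathcal R$ in two regions, using $W+w\in[0,1]$.

*The region $x\le-R$.* The quotient $Q=(f(W+w)-f(W))/w$ is bounded, and $Q\le\frac12$ if $R$ is large. Indeed, $Q\le0$ when $W+w$ lies in a fixed neighbourhood of $1$ on which $f'<0$. Otherwise $-w$ is bounded below and $Q\le f(W)/|w|$. Fix such an $R$, for which (14) also holds. Since $\mathcal R=Qr+(Q-1)\tilde\eta$,
$$r\mathcal R\le\tfrac12r^2+C|r\tilde\eta|.$$

*The region $x>-R$.* Since $|w|\le1$, we have $w^2\le2r^2+2|\tilde\eta|^{3/2}$. Taylor's formula gives
$$r\mathcal R\le f'(W)r^2+C|r|\big(W|\tilde\eta|+r^2+|\tilde\eta|^{3/2}\big).$$

We have $\|\rho\|_\infty\le C\|r\|^{1/2}\|r\|_1^{1/2}$. As $3\theta/2>c$, Hölder's inequality gives $\int_{-R}^\infty|\tilde\eta|^{3/2}e^{cx}dx\le C|\tilde\eta|_*^{3/2}$. The terms containing $\dot s$ contribute $-\langle\rho,\rho_0\rangle^2-c\dot s\|r\|^2$, and $|\dot s|\le C\|r\|$. So (14) gives
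$$\tfrac12\tfrac d{dt}\|r\|^2\le-\mu\|r\|_1^2+C\|r\|\,\|r\|_1^2+C\|r\|\,|\tilde\eta|_*+C\|r\|^{1/2}\|r\|_1^{1/2}|\tilde\eta|_*^{3/2}.$$
While $\|r\|$ is below a small constant, Young's inequality yields
$$\tfrac d{dt}\|r\|^2\le-\mu\|r\|^2+C|\tilde\eta|_*^2 .$$
Finally, $|\tilde\eta|_*\le e^{c|s|}|\eta|_*\le A^3|\eta|_*$ and $\int_0^\sigma|\eta|_*^2dt\le\delta$. For large $m$, therefore, $\|r\|$ stays below that constant up to $\sigma$, and both claims follow. ∎

We will use the immediate bound
$$\langle V_t^2,e^{\nu x}\rangle\le C_A(1+|w_t|_*^2)\qquad(c\le\nu\le2\theta,\ t\le\sigma).\tag{15}$$

### 3.4 The tails

**Lemma 4.** We have
$$\mathbb EF_2(V_\sigma)\le(C+o(1))N^{\alpha/2},\qquad \mathbb E[F_2(V_t);\,t\le\sigma]\le C_A\quad(t\ge L^2),$$
and $\sup_{t\le\sigma}\bar Z_\lambda(V_t)\le CA^2+o_P(1)$.

*Proof.* By (6) and (15), the drift of $Z_c$ is at most $-\frac{\beta^2}2Z_c+C_A(1+|w|_*^2)$.

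For $\nu\in\{\lambda,2\lambda\}$, the drift of $\bar Z_\nu$ is
$$(\nu^2/2+c\nu)\bar Z_\nu-\langle f(V),e^{-\nu x}\rangle\le-\mu_0\bar Z_\nu+2\mu_0\int e^{-\nu x}\mathbf 1_{V<1/2}\,dx .$$
Let $1\le t<\sigma$. Since $P_1(1-V)(x)\le Ce^{\lambda x}\bar Z_\lambda(V)$, there is $x_A\le C\log A$ such that $P_1(1-V_{t-1})\le\frac14$ on $x\le-x_A$ whenever $t-1<\sigma$. Split the last integral into three parts.

- The part over $x\ge s_t-1$ is at most $CA^{2\nu/q}$.
- On $[-x_A,s_t-1]$, the inequality $V_t(x)<\frac12$ forces $|w_t(x-s_t)|\ge W(-1)-\frac12$. So this part is at most $A^C|w_t|_*^2$.
- Call the part over $x\le-x_A$ by the name $\mathsf B_\nu(t)$. There, $V_t(x)<\frac12$ requires the noise term over $[t-1,t]$ to be below $-\frac14$. Lemma 1 and Chebyshev's inequality give
$$\mathbb E[\mathsf B_\nu(t);\,t<\sigma]\le CN^{-1}\,\mathbb E[\bar Z_\nu(V_{t-1});\,t-1<\sigma].$$
This is at most $C_A$ for $\nu=2\lambda$, and at most $C_A/N$ for $\nu=\lambda$.

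Thus the drift of $F_2$ is at most $CF_2$ on $[0,1]$, and afterwards at most
$$-\mu F_2+C_A(1+|w|_*^2)+C\,\mathsf B_{2\lambda}.$$
Integrate this with and without the factor $e^{\mu t}$, using (13) and $T_N=o(N^{\alpha/2})$. We obtain the first two claims, and also $\mathbb E\int_0^\sigma F_2\,dt\le C_AN^{\alpha/2}$.

By (7), the martingale part of $\bar Z_\lambda$ has bracket rate at most $CF_2/N$. It is therefore uniformly $o_P(1)$ up to $\sigma$. Also, $\mathbb E\int_1^{\sigma\vee1}\mathsf B_\lambda\,dt\le C_AT_N/N\to0$. Integrating the drift inequality for $\bar Z_\lambda$ bounds it by $C(A^2+A^C\delta)+o_P(1)$. For large $m$ this is the last claim. ∎

### 3.5 The phase follows the martingale

Put $\varepsilon=A^{-2}$ and $\hat H_t=e^{qs_t}\big(1+q\langle w_t,\psi\rangle\big)$.

**Lemma 5.** With high probability, the following hold on $[0,\sigma]$.

(a) $|\hat H-H|\le\varepsilon/5$ at all times.

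(b) $|e^{qs}-H|\le2\varepsilon$ outside a set of times of measure at most $2L^3$.

(c) $(2A)^{-1}\le e^{qs}\le2A$ and $Z_q\le CA$ at all times.

*Proof.* (a) Put $\psi_t(x)=qe^{qs_t}\psi(x-s_t)$. By (4), (6) and the wave equation,
$$d\hat H=dM(\psi_t)+qe^{qs}\Big(\dot s\,\langle w,q\psi-\psi'\rangle+\big\langle f(W+w)-f(W)-f'(W)w,\ \psi\big\rangle\Big)dt .$$
The absolute value of the drift is at most $CA^2(\dot s^2+|w|_*^2)$. By (13), its integral is at most $CA^8\delta$. Also $\hat H_0=1+O(\delta)$. Lemma 2(i) applies to $\psi_t-bqe^{qx}$. This proves (a) for large $m$.

(b) Put
$$R=(\log L)^2,\qquad \zeta(x)=\frac1{1+e^{-2\beta(x-R)}},\qquad \varphi=bqe^{qx}\zeta,\qquad I_t=\langle V_t,\varphi\rangle\ge0 .$$
The quantity $I$ measures the mass that has not yet reached the front. We have
$$H-I-e^{qs}=(H-\hat H)+qe^{qs}\langle r,\psi\rangle-\langle U,\varphi\rangle+\langle\eta^0,\psi_t-\varphi\rangle+\langle\eta^1,\psi_t-\varphi\rangle .$$
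The second, third and fourth terms are at most $CA^5\delta^{1/2}$, $C_Ae^{-\beta R}$ and $C\delta$ in absolute value. For the last term, note that
$$|\psi_t-\varphi|\le C_A\,e^{qx}\,e^{-2\beta\operatorname{dist}(x,[0,R])}.$$
By Cauchy–Schwarz and Lemma 2(ii), its square has expected time integral at most $C_AR^2L^{-1/2}=o(1)$. So with high probability
$$|H-I-e^{qs}|\le\varepsilon\quad\text{outside a set of times of measure at most }\tfrac12.\tag{16}$$

The part of $I$ coming from $x>L/\beta$ is at most $CF_2/N=o(1)$. In the remaining part, $U$ and $\eta^0$ contribute at most $o(1)+C\delta$. By Lemma 2(ii), the square of the contribution of $\eta^1$ has expected time integral at most $C_AL^2$. So $I_0\le\varepsilon$, and with high probability
$$I\le\varepsilon\quad\text{outside a set of times of measure at most }L^3.\tag{17}$$
Together, (16) and (17) give (b).

(c) We show that $H-I$ is almost nondecreasing over times of order $L^3$. A direct computation gives
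$$\mathcal A^*\varphi=-2\beta bq\,e^{qx}\zeta\zeta'\le0,\qquad \varphi\le Ce^{-2\beta R}e^{kx}.$$
By (15), the drift of $I$ is at most $C_Ae^{-2\beta R}(1+|w|_*^2)$. The martingale part of $H-I$ is $M(bqe^{qx}(1-\zeta))$, which is uniformly $o_P(1)$ by Lemma 2(i). Since $L^3e^{-2\beta R}\to0$, with high probability
$$(H-I)_t\ge(H-I)_\tau-\varepsilon\qquad\text{whenever }\tau\le t\le\min(\tau+2L^3,\sigma).$$
By (17) and $I_0\le\varepsilon$, each $t\le\sigma$ has such a $\tau$ with $I_\tau\le\varepsilon$. Hence $A^{-1}-2\varepsilon\le H-I\le A$ on $[0,\sigma)$.

By (13), $e^{qs}$ changes by at most $\varepsilon$ in unit time. By (16), every unit interval in $[0,\sigma]$ contains a time before $\sigma$ at which $|H-I-e^{qs}|\le\varepsilon$. With $s_0=0$, this proves the bounds on $e^{qs}$.

Finally, $e^{qx}\le C\psi_t(x)$ for $x\ge s_t$. So $Z_q\le C(e^{qs}+|\hat H|)\le CA$ before $\sigma$, and $Z_q$ at most doubles at $\sigma$. ∎

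### 3.6 The law of the martingale

Equation (2) says that $\big(e^{-ky}(\hat G'-q\hat G)\big)'=2e^{-ky}\hat G^2$. Integrating from $y$ to $\infty$ shows that $z^{-\alpha}(G-zG')$ increases to $(\alpha-1)K$ as $z\downarrow0$. Integrating $(G/z)'$ then gives
$$0\le z-G(z)\le Kz^\alpha,\qquad0\le z-zG'(z)\le\alpha Kz^\alpha.\tag{18}$$
Both upper bounds are asymptotic equalities as $z\downarrow0$.

For $\xi>0$ put $z=z(x)=\xi be^{qx}/N$, and define
$$\iota(z)=1-\frac{G(qz/2)}{qz/2}\ \ \text{(Model I)},\qquad\iota(z)=1-\frac{G'(z)}{1-G(z)}\ \ \text{(Model II)}.$$
Since $1-G$ is the Laplace transform of a mean-one variable, $\iota$ is nondecreasing, takes values in $[0,1]$, and has $\iota(0+)=0$. Set
$$\Delta_t=\langle V_t,Nqz\,\iota(z)\rangle,\qquad\mathcal E^\xi_t=\exp(-\xi H_t+\Delta_t).$$
From now on, all $o(1)$ terms are uniform for $\xi$ in bounded sets, and $C_A$ may depend on that bound. Up to $\sigma$ we have $\mathcal E^\xi\le C_A$ and
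$$(\mathcal E^\xi)^2\le\mathcal E^{2\xi},\qquad0\le\Delta\le o(1)(1+F_2),\qquad\Delta_0\le C\xi\delta+o(1).\tag{19}$$
The middle bound follows by splitting the integral at $x=\sqrt L$. The last follows by comparing $V_0$ with $W$.

Write $h_v=H_{vT_N\wedge\sigma}$.

**Lemma 6.** Uniformly in $0\le v\le t_N/T_N$,
$$\mathbb E\,\mathcal E^\xi_{vT_N\wedge\sigma}=\mathcal E_0^\xi+\big(1+O(A^{-1})\big)\,\kappa\int_0^v\mathbb E\big[(\xi h_\tau)^\alpha e^{-\xi h_\tau};\ \tau T_N<\sigma\big]d\tau+o(1).$$

*Proof.* Write $\mathcal E^\xi=\exp(\langle V,Nqz\rangle-\xi H)\,\Pi$. By (6), the first factor is absolutely continuous, with logarithmic derivative $\langle g(V),Nqz\rangle$. We claim that $\Pi$ has drift $-\Pi\,(\langle g(V),\phi\rangle+\varrho)$, where $\phi$ is given below and
$$0\le T_N\varrho\le o(1)(1+|w|_*^2).$$

*Model I.* Here $\Pi=e^{-\langle V,\phi\rangle}$ with $\phi=2NG(qz/2)$. By (2), $\mathcal A^*\phi=\phi^2/(2N)$. Itô's formula gives the stated drift with $\varrho=\langle V^2,\phi^2\rangle/(2N)$. Since $G(z)^2\le z^{2\theta/q}$,
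$$T_N\varrho\le C_AN^{\alpha-2\theta/q}\langle V^2,e^{2\theta x}\rangle .$$
The claim follows from (15) and $2\theta>k$.

*Model II.* Here $\Pi=\prod_i(1-G_i)$ with $G_i=G(z(x_i))$. Put $\phi=NqzG'(z)$. By (2), the drift of $\Pi$ is $\Pi$ times
$$\sum_iG_i-\sum_{j<i}\pi_{ij}\frac{G_j-G_i}{1-G_i}.$$
Now $\sum G_i=\langle V,\phi\rangle$, and (1) gives $\sum\pi_{ij}(G_j-G_i)=\langle f(V),\phi\rangle$. So the drift has the stated form, with
$$\varrho=\sum_{j<i}\pi_{ij}\frac{(G_j-G_i)G_i}{1-G_i}\le \frac{C_A}N .$$
The inequality holds because $\sum_iz(x_i)\le C_A$ and $\pi_{ij}\le C/N$. This proves the claim.

In both models, therefore, $\mathcal E^\xi$ has drift $\mathcal E^\xi\big(\langle g(V),Nqz-\phi\rangle-\varrho\big)$. By (18), the function $T_N(Nqz-\phi)$ is nonnegative, is bounded by $\omega K(\xi b)^\alpha e^{kx}$, and converges to that bound pointwise. Since $c<k<2\theta$,
$$\langle|g(W+w)-g(W)|,e^{kx}\rangle\le C(|w|_*+|w|_*^2).$$
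Using (5), we find that $T_N$ times the drift equals
$$\kappa\,\xi^\alpha e^{ks}\,\mathcal E^\xi+o(1)+O\big(C_A(|w|_*+|w|_*^2)\big).$$
By (13), the error terms vanish when integrated over $[0,\sigma]$ and divided by $T_N$.

By (19) and Lemma 4, we may replace $\mathcal E^\xi$ by $e^{-\xi H}$ in the expected integral, at cost $o(1)$. By Lemma 5(b) and $H\ge A^{-1}$, we may replace $e^{ks}$ by $(1+O(A^{-1}))H^\alpha$. ∎

**Proposition 7.** There is an event $\mathcal O\subset\{\sigma=t_N\}$, determined at time $\sigma$, such that
$$\mathbb P(\mathcal O^c)\le C/A+o(1),\qquad V_\sigma(\cdot+s_\sigma)\in\mathcal N\ \text{ on }\mathcal O .$$
Let $N\to\infty$ and then $A\to\infty$. Uniformly in $V_0\in\mathcal N$, the variable $s_\sigma$ converges in law to $\mathcal Y_T$, and
$$\mathbb E[e^{\gamma s_\sigma};\mathcal O]\to e^{T\Lambda(\gamma)}\qquad(|\gamma|\le q/2).$$

*Proof. Step 1: early stopping is unlikely.* Integrate Lemma 6 over $\xi\in(0,A)$. Use $\mathcal E^\xi\ge e^{-\xi H}$, $h\ge A^{-1}$ and (19). This gives
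$$\mathbb Eh_v^{-1}\le C+C\int_0^v\mathbb Eh_\tau^{-1}d\tau+o(1).$$
By Gronwall's inequality, $\mathbb Eh_v^{-1}\le C+o(1)$. Also $\mathbb Eh_v=1$. So the first exit in (9) has probability at most $C/A+o(1)$.

By Lemma 4, the same bound holds for the exit through $F_2$. The other three exits have probability $o(1)$, by Lemmas 2(iii), 4 and 5(c). Hence
$$\mathbb P(\sigma<t_N)\le C/A+o(1).\tag{20}$$

*Step 2: the law of $H_\sigma$.* Lemma 6 and (19) give $\mathbb E(\mathcal E^\xi_{vT_N\wedge\sigma})^2\le C+o(1)$. On $\{\sigma<vT_N\}$ use Cauchy–Schwarz and (20). On the complement use (19) and Lemma 4. For $v\ge L^2/T_N$, Lemma 6 then becomes
$$\mathbb Ee^{-\xi h_v}=e^{-\xi}+\kappa\int_0^v\mathbb E\big[(\xi h_\tau)^\alpha e^{-\xi h_\tau}\big]d\tau+O(A^{-1/2})+o(1).$$

Fix $p\in(0,1)$. Subtract both sides from $1$ and integrate against $p\,\xi^{-1-p}d\xi/\Gamma(1-p)$. Since $\mathbb Eh=1$, each main term is at most $C\min(1,\xi)$. So very small and very large $\xi$ contribute uniformly little. We obtain
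$$\mathbb Eh_v^p=1+\Lambda(pq)\int_0^v\mathbb Eh_\tau^p\,d\tau+\text{error},$$
where the error vanishes in the iterated limit, uniformly in these $v$.

Gronwall's inequality gives $\mathbb EH_\sigma^p\to e^{T\Lambda(pq)}$. The variables $\log H_\sigma$ are tight by Step 1, and a moment generating function on an interval determines the law. So $q^{-1}\log H_\sigma$ converges in law to $\mathcal Y_T$. By uniform integrability, $\mathbb EH_\sigma^p\to e^{T\Lambda(pq)}$ also for $|p|\le\frac12$.

*Step 3: the final state.* Work on $\{\sigma=t_N\}$. Lemmas 2(iii) and 3 give $\|r_{t_N}\|+|\eta^0_{t_N}|_*=o_P(1)$.

For $\tau\in[t_N-1,t_N]$, the function $\eta^1_{t_N}$ equals $S_{t_N-\tau}\eta^1_\tau$ plus a stochastic integral. By Lemma 1, that integral has variance at most $C/N$ at each point. The operators $S_v$, $v\le1$, are bounded for $|\cdot|_*$. Averaging over $\tau$ and using Lemma 2(iii), we get $\eta^1_{t_N}\to0$ in $L^1_{\rm loc}$, in probability. The same therefore holds for $w_{t_N}$.

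By Lemma 4, $F_2(V_{t_N})$ is tight on this event. So (8) gives $d(V_{t_N}(\cdot+s_{t_N}))=o_P(1)$.

Let $\mathcal O$ be the event that $\sigma=t_N$, that $V_\sigma(\cdot+s_\sigma)\in\mathcal N$, and that Lemma 5(a) holds. Its probability is as claimed. On $\mathcal O$ we have $|\langle w_\sigma,\psi\rangle|\le C\delta$, so $|qs_\sigma-\log H_\sigma|\le C/A$. Step 2 completes the proof. ∎

## 4. Proofs of the main results

### Proof of Theorem A

Let $\Phi_t$ solve the deterministic equation in the moving frame, with $\Phi_0=\mathbf 1_{x<0}$. Rothe's theorem for pushed fronts [R] states that $\Phi_t\to W(\cdot-x_0)$ uniformly, for some $x_0$.

For large $t$, it follows that $f(\Phi_t)\le\frac{c^2}2\Phi_t$ on a fixed right half-line, and $\Phi_t\ge\frac12$ on a fixed left half-line. The maximum principle on these half-lines gives $\Phi_t\le Ce^{-cx}$ and $1-\Phi_t\le Ce^{2\lambda x}$. Hence $d(\Phi_t(\cdot+x_0))\to0$. Given $A$, fix $t_0$ with $d(\Phi_{t_0}(\cdot+x_0))\le\delta/2$.

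Lemma 1 and Gronwall's inequality give
$$\sup_x\mathbb E|V_{t_0}(x)-\Phi_{t_0}(x)|\le C_AN^{-1/2}.$$
Also $\mathbb EF_2(V_{t_0})\le C_A$. By (8), $V_{t_0}(\cdot+x_0)\in\mathcal N$ with high probability.

Given $0<t_1<\dots<t_n$, apply Proposition 7 and the Markov property successively on $[t_0,t_1T_N]$, $[t_1T_N,t_2T_N]$, and so on. Outside an event of probability $C/A+o(1)$, each $V_{t_iT_N}$ is within $\delta$ in $L^1$ of a translate of $W$. The translation is $x_0$ plus the sum of the first $i$ phase increments.

Proposition 7 is uniform in the initial state. So as $N\to\infty$ and then $A\to\infty$, these increments converge jointly to the independent increments of $\mathcal Y$. ∎

### Restarting after a failure

To pass to infinite time we must handle $\mathcal O^c$. Monotone comparison lets us restart from $\mathcal N$ at a cost that does not grow with $N$.

**Lemma 8.** There is $C_1$ such that the following holds for large $A$ and then large $N$, with $D=C_1\log A$. Every state $V$ with $F_1(V)\le2A^3$ and $F_2(V)\le2AN^{\alpha/2}$ satisfies
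$$V^-(\cdot+D)\le V\le V^+(\cdot-D)\qquad\text{for some }V^\pm\in\mathcal N.$$

*Proof.* Choose states $W^N$ with $d(W^N)\to0$ and $F_2(W^N)\le C$. In Model I, cut off the tails of $W$ beyond $\pm N$. In Model II, round $W$ to the nearest multiple of $1/N$. Define the states
$$V^+=\max(W^N,V(\cdot+D)),\qquad V^-=\min(W^N,V(\cdot-D)).$$
They satisfy the required inequalities, and
$$|V^+-W^N|\le\min\big(1-W^N,\,V(\cdot+D)\big),\qquad|V^--W^N|\le\min\big(W^N,\,1-V(\cdot-D)\big).$$
Split the integral for $V^+$ at $-R$, and the integral for $V^-$ at $R$. This gives
$$d(V^\pm)\le d(W^N)+Ce^{-\lambda_1R}+CA^3e^{(q+\lambda)R-\lambda D}.$$
Also $F_2(V^\pm)\le C+2Ae^{-\lambda D}N^{\alpha/2}$. Take $R$, and then $D$, to be large multiples of $\log A$. ∎

### Proof of Theorem B

Let $\gamma_0=\min(\lambda,q/2,1/(2C_1))$ and $\Lambda_\pm=\Lambda(\gamma)\pm\epsilon$. Apply Proposition 7 with $t_N=T_N$. Since $e^{|\gamma|D}\le A^{1/2}$, we can fix $A$ and $\vartheta<1$ so that, for large $N$ and all $V_0\in\mathcal N$, we have $\mathbb P(\mathcal O)\ge\frac12$ and
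$$\mathbb E[e^{\gamma s_\sigma-\Lambda_+};\mathcal O]+e^{|\gamma|D+|\Lambda_+|}\,\mathbb P(\mathcal O^c)\le\vartheta,\qquad\mathbb E[e^{\gamma s_\sigma-\Lambda_-};\mathcal O]\ge1.\tag{21}$$

Among $[0,1]$-valued functions with a given value of $X$, the step function minimises $Z_q$ and $\bar Z_\lambda$. Hence $e^{qX}\le qZ_q$ and $e^{-\lambda X}\le\lambda\bar Z_\lambda$. In particular $|X(V_t)|\le C_A$ for $t\le\sigma$, and the quantity
$$\mathfrak m(t)=\sup_{\tau\le t}\ \sup_{V_0\in\mathcal N}\ e^{-\Lambda_+\tau/T_N}\,\mathbb Ee^{\gamma X(V_\tau)}$$
is finite.

*Upper bound.* The event $\{\tau<\sigma\}$ contributes at most $C_A$ to $\mathfrak m(t)$. On $\{\sigma\le\tau\}$, apply the strong Markov property at $\sigma$. On $\mathcal O$, the state $V_\sigma$ is a member of $\mathcal N$ translated by $s_\sigma$. On $\mathcal O^c$, by (10), Lemma 8 and monotonicity, we may replace it by $V^+(\cdot-D)$ if $\gamma\ge0$, and by $V^-(\cdot+D)$ if $\gamma<0$. By (21),
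$$\mathfrak m(t)\le C_A+\vartheta\,\mathfrak m(t).$$
So $\mathfrak m(t)\le C_A/(1-\vartheta)$ for all $t$.

*Lower bound.* Restrict to the event that $\mathcal O$ occurs in each of the first $\lfloor t/T_N\rfloor+1$ periods of length $T_N$. Use (21) for the complete periods before $t$. For the last period use $\mathbb P(\mathcal O)\ge\frac12$ and $|X|\le C_A$. This gives
$$\mathbb Ee^{\gamma X(V_t)}\ge C_A^{-1}e^{\Lambda_-t/T_N}.$$

Both bounds hold for every $V_0\in\mathcal N$. Lemma 8 and monotonicity transfer them to $V_0=\mathbf 1_{x<0}$, at the cost of a factor $e^{|\gamma|D}$. Since $X(V_t)=X_t-ct$, the theorem follows. ∎

### Proof of Corollary C

Apply Theorem B with $\pm\gamma$, where $\gamma>0$, and with $\epsilon=\gamma^2$. For large $N$,
$$-\frac{\Lambda(-\gamma)}\gamma-\gamma\ \le\ T_N(v_N-c)\ \le\ \frac{\Lambda(\gamma)}\gamma+\gamma .$$
For limit points of $\mathbb EX_t/t$ this follows from Jensen's inequality. For those of $X_n/n$ it follows from Markov's inequality and the Borel–Cantelli lemma. Now let $\gamma\downarrow0$ and use $\Lambda'(0)=-\kappa\Gamma(\alpha)/q$.

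By Theorem A, $X_{tT_N}-ctT_N$ converges in law to $X(W)+x_0+\mathcal Y_t$. By Theorem B, it has exponential moments bounded uniformly in $N$. Hence its variance converges. ∎

## References

- [AW] D. Aronson, H. Weinberger, *Multidimensional nonlinear diffusion arising in population genetics*, Adv. Math. 30 (1978).
- [BDMM] É. Brunet, B. Derrida, A. Mueller, S. Munier, *Phenomenological theory giving the full statistics of the position of fluctuating pulled fronts*, Phys. Rev. E 73 (2006).
- [BHK] G. Birzu, O. Hallatschek, K. Korolev, *Fluctuations uncover a distinct class of traveling waves*, PNAS 115 (2018); arXiv:1709.01601.
- [BMS] C. Barnes, L. Mytnik, Z. Sun, *Effect of small noise on the speed of reaction-diffusion equations with non-Lipschitz drift*, arXiv:2107.09377.
- [DD] G. Da Prato, A. Debussche, *Strong solutions to the stochastic quantization equations*, Ann. Probab. 31 (2003).
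- [EFHP] A. Etheridge, R. Forien, T. Hughes, S. Penington, *Fluctuations for fully pushed stochastic fronts*, arXiv:2604.00128.
- [FST] F. Foutel-Rodier, E. Schertzer, J. Tourniaire, *Convergence of spatial branching processes to α-stable CSBPs: genealogy of semi-pushed fronts*, arXiv:2402.05096.
- [GS] P. Groisman, N. Soprano-Loto, *Rank dependent branching-selection particle systems*, arXiv, August 2020.
- [KNS] D. Kessler, Z. Ner, L. Sander, *Front propagation: precursors, cutoffs, and structural stability*, Phys. Rev. E 58 (1998).
- [KS] J. Krüger, W. Stannat, *A multiscale-analysis of stochastic bistable reaction–diffusion equations*, Nonlinear Anal. 162 (2017).
- [Ky] A. Kyprianou, *Travelling wave solutions to the K-P-P equation: alternatives to Simon Harris' probabilistic analysis*, Ann. Inst. H. Poincaré Probab. Statist. 40 (2004).
- [Ma] P. Maillard, *Speed and fluctuations of N-particle branching Brownian motion with spatial selection*, Probab. Theory Related Fields 166 (2016).
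- [Me] J. Mercer, *Branching Brownian motion with rank-based selection and reaction-diffusion equations*, arXiv:2605.04860.
- [MMQ] C. Mueller, L. Mytnik, J. Quastel, *Effect of noise on front propagation in reaction-diffusion equations of KPP type*, Invent. Math. 184 (2011).
- [MMR] C. Mueller, L. Mytnik, L. Ryzhik, *The speed of a random front for stochastic reaction-diffusion equations with strong noise*, Comm. Math. Phys. 384 (2021).
- [R] F. Rothe, *Convergence to pushed fronts*, Rocky Mountain J. Math. 11 (1981).
- [T] J. Tourniaire, *A branching particle system as a model of semipushed fronts*, arXiv:2111.00096.
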